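\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\B}{\mathrm B}
\newcommand{\C}{\mathrm C}

\begin{document}

\title{Optimal atlases and covers of contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The covering number $\C(M,\xi)$ of a closed connected contact manifold of dimension $2n+1$ is the least number of copies of the standard contact $\R^{2n+1}$ that cover it. Chekanov, van Koert, and Schlenk proved that it lies between the smooth ball covering number $\B(M)$ and $2n+2$, and they computed it in dimension $3$. We compute it in every dimension. It equals $2$ if the complement of a point is the standard contact $\R^{2n+1}$, and it equals
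\[
\max\{\B(M),3\}
\]
otherwise. In particular, every contact sphere has an atlas of three charts. The formula follows from a general flexibility theorem: if three or more nonempty open subsets of a connected contact manifold can be moved by smooth isotopies to cover a compact set, then they can be moved by contact isotopies to cover it. For two sets this fails in every dimension. The proof adapts the handle trades of Singhof and Sadykov to contact geometry.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
By Darboux's theorem, a closed contact manifold is glued from finitely many standard pieces. It is natural to ask how many are needed. The smooth version of this question is classical. For a closed connected manifold $M$, let $\B(M)$ be the least number of open subsets diffeomorphic to Euclidean space that cover $M$. This number is at least the Lusternik--Schnirelmann category $\cat M$, normalized so that a point has category $1$. Luft bounded $\B(M)$ in terms of dimension and connectivity~\cite{Lu}, and Singhof proved that $\B(M)=\cat M$ when the category is large enough~\cite{Si}. Rudyak and Schlenk studied the corresponding number for symplectic manifolds, where volume imposes a further restriction~\cite{RS}.

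Chekanov, van Koert, and Schlenk posed the problem for contact manifolds~\cite{CKS}. A \emph{contact chart} in a contact manifold $(M,\xi)$ of dimension $2n+1$ is an open subset contactomorphic to the standard $\R^{2n+1}$. For closed connected $M$, the \emph{contact covering number} $\C(M,\xi)$ is the least number of contact charts covering $M$. They proved that
\begin{equation}\label{eq:known}
\B(M)\le \C(M,\xi)\le 2n+2,
\end{equation}
and they determined $\C(M,\xi)$ for all contact $3$-manifolds. They also showed that every odd-dimensional sphere of dimension at least $3$ carries a contact structure with $\C\ge3$. Thus the covering number does see contact rigidity. In dimensions at least $5$ its computation remained open, and to our knowledge no general upper bound better than \eqref{eq:known} was available. For an overtwisted sphere, for example, the known range was $3\le\C\le2n+2$.

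We solve this problem. The rigidity just mentioned turns out to affect only covers by two sets, and this remains true when the charts are replaced by open sets of arbitrary shape.

\subsection{Main theorem and consequences}
All manifolds are smooth and have no boundary unless stated otherwise. Contact structures need not be coorientable. For an open subset $X$ of a contact manifold, $\Diff(X)$ and $\Cont(X)$ denote the groups of time-one maps of smooth and contact isotopies with compact support in $X$.

\begin{theorem}[Main theorem]\label{th:main}
Let $(M,\xi)$ be a connected contact manifold of dimension $2n+1\ge3$, let $A\subseteq M$ be compact, and let $V_1,\ldots,V_\ell$ be nonempty open subsets of $M$ with $\ell\ge3$. Then the following conditions are equivalent:
\begin{enumerate}
\item[\textup{(i)}] There are $h_1,\ldots,h_\ell\in\Diff(M)$ with $A\subseteq h_1(V_1)\cup\cdots\cup h_\ell(V_\ell)$.
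\item[\textup{(ii)}] There are $\varphi_1,\ldots,\varphi_\ell\in\Cont(M)$ with $A\subseteq \varphi_1(V_1)\cup\cdots\cup \varphi_\ell(V_\ell)$.
\end{enumerate}
\end{theorem}

The content of the theorem is the implication (i)$\Rightarrow$(ii). Applied to charts, it gives the covering number.

\begin{theorem}[Contact covering number]\label{th:number}
Let $(M,\xi)$ be a closed connected contact manifold of dimension $2n+1\ge3$. If the complement of a point in $M$ is contactomorphic to the standard $\R^{2n+1}$, then $\C(M,\xi)=2$. In every other case,
\[
\C(M,\xi)=\max\{\B(M),3\}.
\]
In particular, $\C(M,\xi)=\B(M)$ whenever $M$ is not homeomorphic to a sphere.
\end{theorem}

Thus, outside of homotopy spheres, the covering number does not depend on the contact structure. In dimension $3$ this agrees with the values found in~\cite{CKS}.

\begin{example}[Spheres]\label{ex:sphere}
Every contact structure on $S^{2n+1}$ has an atlas of three charts. If $\xi$ is overtwisted, then so is the complement of a point, whereas the standard $\R^{2n+1}$ is not~\cite{BEM,Ni}. Hence $\C(S^{2n+1},\xi)=3$. Taking $V_1=V_2$ to be a contact chart, we see that Theorem~\ref{th:main} fails for $\ell=2$ in every dimension.
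\end{example}

\begin{example}[Highly connected manifolds]
Luft proved that a closed $k$-connected $m$-manifold with $k\le m-3$ satisfies $\B(M)\le\ell$ whenever $\ell(k+1)>m$~\cite{Lu}. Hence, for $n\ge2$, every contact structure on a closed $(n-1)$-connected $(2n+1)$-manifold has $\C\le3$, with equality if the manifold is not a homotopy sphere. This covers all simply connected $5$-manifolds, the unit cotangent bundles of the spheres $S^{n+1}$, and the links of isolated hypersurface singularities in $\mathbb C^{n+2}$.
\end{example}

We do not decide whether, in dimensions at least $5$, a closed contact manifold with standard punctured complement must be the standard sphere. This is a contact form of the Schoenflies problem, and the formula of Theorem~\ref{th:number} does not depend on its answer.

\subsection{Outline of the paper and relation to earlier work}
In \S\ref{s:prelim} we fix coordinates and record elementary facts. In \S\ref{s:obstruction} we characterize covers by two charts. The argument is the contact form of Brown's theorem on monotone unions of cells~\cite{Br}.

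The rest of the proof is modeled on handle trading for fillings, which goes back to Takens~\cite{Ta} and Singhof~\cite{Si}. We follow the form given to it by Sadykov~\cite[\S\S7--8]{Sa}. There a product region is removed from a \emph{donor} sector. Its cocore is filled by labeled pieces, which are thickened and passed to the \emph{receiving} sectors. The filling is chosen so that the receivers acquire only harmless handles. Earlier simplifications therefore survive, and the process terminates.

In our setting a piece is harmless if it can be engulfed by a contact isotopy. The product region is a family of Reeb segments in a Darboux box, and its base plays the part of the cocore. In \S\ref{s:filling} we fill the base with three labels: two families of disjoint cells, and a union of symplectic subspaces of codimension $2$. The cells come from shifted grids, a device of dimension theory~\cite{Os}. Covers by disjoint small cubes also underlie the upper bounds of~\cite{RS,CKS}, following an idea of Gromov. Those arguments use cubes for all labels, and so they need $\dim M+1$ labels.

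In \S\ref{s:engulfing} we engulf the thickened pieces. A receiver can engulf a column over a cell, provided it meets the column only near the top. The donor can engulf a wall over a symplectic subspace of codimension $2$ by pushing it along a thin helix. This push is a version of Nash's twist~\cite{Na}. It belongs to the same circle of ideas as Gromov's $h$-principle for isocontact embeddings~\cite{Gr} and its quantitative symplectic relatives~\cite{BO}. We give a direct proof.

In \S\ref{s:trading} we combine these steps into a trade. It differs from the trades of~\cite{Sa} in that the donor keeps a share of the region. In \S\ref{s:sufficiency} we replace a smooth isotopy by finitely many trades and prove Theorems~\ref{th:main} and~\ref{th:number}. In \S\ref{s:ls} we give estimates in terms of category and the fundamental group.

\section{Contact preliminaries}\label{s:prelim}

Write points of $\R^{2n+1}$ as $(x,z)$ with $x=(q,p)\in\R^{2n}$, and let $\omega=\sum dq_i\wedge dp_i$. The standard contact structure is the kernel of
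\[
\alpha=dz+\tfrac12\omega(x,dx).
\]
We call the direction $\partial_z$ \emph{vertical}. \emph{Darboux coordinates} are given by a contact embedding of an open subset of $M$ into $\R^{2n+1}$. An open round ball in $\R^{2n+1}$ is contactomorphic to the whole space~\cite{CKS}, so every point of $M$ lies in a contact chart.

A function $H(x,z)$ defines the contact vector field $X_H$ with equations
\begin{equation}\label{eq:field}
\dot x=v_H+\tfrac12H_z\,x,\qquad \dot z=H-\tfrac12\,d_xH(x),\qquad\text{where }\ \omega(v_H,\cdot)=-d_xH.
\end{equation}
Indeed, $\alpha(X_H)=H$ and $L_{X_H}\alpha=H_z\alpha$. Every contact vector field has this form. Multiplying $H$ by a cutoff function therefore extends a contact field from a neighborhood of a compact set to all of $M$, with support as close to that set as we wish.

The form $\alpha$ is preserved by linear symplectic maps of $\R^{2n}$ and by the \emph{recentering maps}
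\begin{equation}\label{eq:recenter}
(x,z)\longmapsto\bigl(x-c,\ z-z_0+\tfrac12\omega(c,x-c)\bigr).
\end{equation}
All of these maps preserve the oriented vertical lines. The dilations $\delta_t(x,z)=(tx,t^2z)$, $t>0$, form the contact flow of $H=2z$.

\begin{lemma}\label{l:points}
Let $X\subseteq M$ be open and connected. Then $\Cont(X)$ acts transitively on $X$, and it can move any finite subset of $X$ into any nonempty open subset of $X$.
\end{lemma}
\begin{proof}
By \eqref{eq:field}, a contact field can take any value at a given point. The orbits are therefore open, and there is only one. The complement of a finite set in $X$ is connected, so the points can be moved one at a time with the others fixed.
\end{proof}

\begin{lemma}\label{l:chart}
If $y$ is a regular point of a smooth function $\rho$ on $M$, then there are Darboux coordinates centered at $y$ with $\partial_z\rho(y)>0$.
\end{lemma}
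\begin{proof}
Start with any Darboux coordinates centered at $y$. If $d\rho$ vanishes on $\xi_y=\R^{2n}\times\{0\}$, then $\partial_z\rho(y)\ne0$, and we correct the sign, if necessary, by $(q,p,z)\mapsto(q,-p,-z)$. Otherwise choose $v\in\R^{2n}$ with $d\rho(\partial_z+v)>0$. The field of $H=z\,\omega(x,v)$ vanishes at the origin and has linear part $(x,z)\mapsto(zv,0)$. Its time-one map is defined near the origin and sends $\partial_z$ to $\partial_z+v$. Compose the parametrization with this map.
\end{proof}

\section{The obstruction to two charts}\label{s:obstruction}

The next lemma is a form of the contact disc theorem~\cite[\S2.6]{Ge}.

\begin{lemma}\label{l:extend}
Let $D\subset\R^{2n+1}$ be a closed ball centered at the origin, and let $e$ be a contact embedding of a neighborhood of $D$ into $\R^{2n+1}$. Then $e|D$ extends to a contactomorphism of $\R^{2n+1}$.
\end{lemma}
\begin{proof}
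After recentering, $e(0)=0$. Since $de_0$ preserves $\{z=0\}$, the contact embeddings $e_t=\delta_{1/t}\circ e\circ\delta_t$ extend smoothly to $t=0$. The limit has the form $e_0(x,z)=(Jx,\kappa z+k(x))$, with $J$ linear and invertible, $\kappa\ne0$, and $k$ quadratic. It is thus a contactomorphism of $\R^{2n+1}$. Cutting off the Hamiltonian of the isotopy $e_t$ gives $\theta\in\Cont(\R^{2n+1})$ with $\theta\circ e_0=e$ on $D$.
\end{proof}

\begin{proposition}\label{p:two}
Let $(M,\xi)$ be closed and connected, and let $y\in M$. Then $\C(M,\xi)=2$ if and only if $M\setminus\{y\}$ is contactomorphic to the standard $\R^{2n+1}$.
\end{proposition}
\begin{proof}
By Lemma~\ref{l:points}, the condition does not depend on $y$. If it holds, then $M\setminus\{y\}$ and a chart containing $y$ cover $M$. One chart cannot cover a closed manifold.

Conversely, let $M=U\cup V$ be a union of two contact charts. Take $y\in M\setminus U$ and center the coordinates of $V$ at $y$. The set $M\setminus U$ is compact in $V$. A cut-off dilation fixes $y$ and moves this set into any given neighborhood of $y$. Hence every compact subset of $M\setminus\{y\}$ lies in a contact chart that avoids $y$.

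Exhaust $M\setminus\{y\}$ by compact sets $K_k$. We construct contact embeddings $f_k\colon\R^{2n+1}\to M\setminus\{y\}$ and increasing closed balls $D_k$, centered at $0$ and of radius at least $k$, such that $f_k(D_k)\supseteq K_k$ and $f_{k+1}=f_k$ on $D_k$. The first step is given by the preceding paragraph. Given $f_k$, choose a contact embedding $g\colon\R^{2n+1}\to M\setminus\{y\}$ whose image contains $f_k(D_k)\cup K_{k+1}$. By Lemma~\ref{l:extend}, $g^{-1}f_k|D_k$ extends to a contactomorphism $\theta$ of $\R^{2n+1}$. Put $f_{k+1}=g\theta$ and take $D_{k+1}$ large enough. The limit of the $f_k$ is a contactomorphism onto $M\setminus\{y\}$.
\end{proof}

\section{A filling of the base with three labels}\label{s:filling}

Let $x_1,\ldots,x_{2n}$ be linear coordinates on $\R^{2n}$. The subspace $\{x_i=x_k=0\}$ is symplectic exactly when $\omega(v_{x_i},v_{x_k})\ne0$. A generic choice of coordinates satisfies this for all $i\ne k$, and we fix such a choice.

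For $\varepsilon>0$, let $\mathcal P_2$ be the family of open cells cut out by the hyperplanes $x_i\in\varepsilon\Z$. Let $\mathcal P_3$ be the family cut out by the hyperplanes $x_i\in\varepsilon(\Z+\frac12)$. Each family consists of pairwise disjoint open parallelepipeds. Put
\[
\Lambda=\bigcup_{i\ne k}\{x_i\in\varepsilon\Z,\ x_k\in\varepsilon(\Z+\tfrac12)\}.
\]

\begin{lemma}\label{l:grid}
The set $\Lambda$ is a locally finite union of affine symplectic subspaces of codimension $2$. Every point of $\R^{2n}\setminus\Lambda$ lies in a cell of $\mathcal P_2$ or of $\mathcal P_3$.
\end{lemma}
\begin{proof}
The first assertion follows from the choice of coordinates. A point lying in no cell has a coordinate in $\varepsilon\Z$ and a coordinate in $\varepsilon(\Z+\frac12)$. These are different coordinates, so the point lies in $\Lambda$.
\end{proof}

The three labels have spines of dimensions $2n-2$, $0$, and $0$. These numbers realize the equality case $\sum(d_i+1)=2n+1$ of the sector bound in~\cite[\S5.2]{Sa}. This count is the reason that three sets suffice in every dimension.

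\section{Columns and walls}\label{s:engulfing}

Throughout the rest of the paper, $(M,\xi)$ is connected and has dimension $2n+1\ge3$.

\subsection{Columns}
A \emph{column} is an open set $Q\subset M$ of the form $P\times(a,b)$ in some Darboux coordinates, where $P\subset\R^{2n}$ is an open parallelepiped centered at the origin. A \emph{head} of $Q$ is a set $P\times(c,b)$ with $a<c<b$.

\begin{lemma}\label{l:column}
Let $Q$ be a column with a head $Q^+$, and let $Z\subset Q$ be compact.
\begin{enumerate}
\item There is $\psi\in\Cont(Q)$ with $\psi(Z\cup Q^+)\subseteq Q^+$.
\item For every neighborhood $U$ of the center of $Q$, there is $\psi\in\Cont(Q)$ with $\psi(Z)\subset U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $h\ge0$ with compact support in $P$, equal to $1$ near the projection of $Z$, and nonincreasing along rays from the origin. A product of even bump functions of the coordinates of $P$ will do. Choose $k\ge0$ with compact support in $(a,b)$, equal to $1$ near an interval containing $c$ and the heights of all points of $Z$. For $H=h(x)k(z)$, formula \eqref{eq:field} gives
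\[
\dot z=k(z)\bigl(h(x)-\tfrac12dh(x)\bigr)\ge0 .
\]
Hence the forward flow preserves $Q^+$. A point of $Z$ outside $Q^+$ moves with velocity $\partial_z$ until it has entered $Q^+$. The time $b-a$ map proves (1).

For (2), translate $z$ so that the center is the origin. The sets $\delta_t(Z)$, $0<t\le1$, stay in a compact subset of $Q$, so the dilation flow can be cut off inside $Q$.
\end{proof}

\begin{proposition}[Receiving columns]\label{p:columns}
Let $V\subseteq M$ be open and nonempty, and let $K\subset V$ be compact. Let $Q_1,\ldots,Q_r$ be pairwise disjoint columns. Suppose that each $Q_i$ either misses $K$ or has a head $Q_i^+$ with
\[
K\cap Q_i\subseteq Q_i^+\subseteq V.
\]
Then for any compact sets $Z_i\subset Q_i$ there is $\varphi\in\Cont(M)$ with $K\cup Z_1\cup\cdots\cup Z_r\subset\varphi(V)$.
\end{proposition}
\begin{proof}
Let $I$ be the set of indices for which $Q_i$ meets $K$. Apply Lemma~\ref{l:column}(1) in each $Q_i$ with $i\in I$, and let $\psi_1$ be the product of the resulting maps. The compact set
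\[
K'=\psi_1\Bigl(K\cup\bigcup_{i\in I}Z_i\Bigr)
\]
lies in $V$ and misses the columns $Q_i$ with $i\notin I$.

Every component of $M\setminus K'$ meets $V$. This is clear if $K'$ is empty; otherwise the component has a boundary point in $K'\subset V$. By Lemma~\ref{l:points}, some $\psi_3\in\Cont(M\setminus K')$ moves the centers of the columns $Q_i$, $i\notin I$, into $V$. By Lemma~\ref{l:column}(2), there is $\psi_2$, supported in these columns, that moves each $Z_i$ with $i\notin I$ into $\psi_3^{-1}(V)$. Take $\varphi=(\psi_3\psi_2\psi_1)^{-1}$.
\end{proof}

\subsection{Walls}
Consider a set
\[
\sigma=\{(x,z):x\in\tau,\ a\le z\le g(x)\}
\]
in Darboux coordinates, where $\tau\subset\R^{2n}$ is compact and $g\ge a$ is continuous. A subset of $\sigma$ is \emph{grounded} if it contains the bottom $\tau\times\{a\}$ and, together with each of its points, the vertical segment from that point to the bottom. We call $\sigma$ a \emph{wall} if $\tau$ lies in an affine symplectic subspace of codimension $2$.

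\begin{proposition}[Engulfing a wall]\label{p:wall}
Let $\sigma$ be a wall, and let $L\subset M$ be a compact set such that $L\cap\sigma$ is grounded. For every open set $O\supset L$ there is $\varphi\in\Cont(M)$ with $L\cup\sigma\subset\varphi(O)$.
\end{proposition}
\begin{proof}
After a recentering and a linear symplectic change, the coordinates are $(y,w,z)$ with $y\in\R^{2n-2}$ and $w=u+iv\in\mathbb C$, the form $\omega$ restricts to $du\wedge dv$ on the $w$-plane, and $\sigma\subset\{w=0\}$. The wall is still a union of vertical segments indexed by $y\in\tau$.

\medskip
\noindent\emph{Step 1. The vertical displacement.}
For $y\in\tau$, let $f_-(y)$ be the greatest height of a point of $\sigma\cap L$ over $y$. Let $f_+(y)$ be the least height of a point of $\sigma\setminus O$ over $y$, or $+\infty$ if there is none. Then $f_-$ is upper semicontinuous and $f_+$ is lower semicontinuous. Since $L\cap\sigma$ is grounded, $f_-<f_+$. A partition of unity gives a smooth function $\mu$ on $\R^{2n-2}$ and a number $\delta>0$ with
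\[
f_-<\mu<\mu+\delta<f_+\quad\text{on }\tau .
\]
The compact set $\sigma_+=\sigma\cap\{z\ge\mu(y)\}$ misses $L$, and the compact set $\sigma_-=\sigma\cap\{z\le\mu(y)+\delta\}$ lies in $O$.

Choose a smooth function $r\ge0$ on $\R$ with $r(t)=0$ for $t\le0$ and $0\le t-r(t)^4\le\delta$ for $t\ge0$. For example, cut off $t^{1/4}$ between $\delta/2$ and $\delta$. Put $s(y,z)=r(z-\mu(y))$. For $(y,0,z)\in\sigma_+$, the path
\begin{equation}\label{eq:path}
t\longmapsto\bigl(y,\,0,\,z-t^4s(y,z)^4\bigr),\qquad 0\le t\le1,
\end{equation}
stays in $\sigma_+$ and ends in $\sigma_-$.

\medskip
\noindent\emph{Step 2. The twist.}
Let $\eta>0$, and let $T$ be the time-one map of the Hamiltonian $\eta^{-4}|w|^4$ on $\R^{2n+1}$. By \eqref{eq:field}, $T$ preserves $\alpha$, $y$, and $|w|$, and it lowers $z$ by $\eta^{-4}|w|^4$. It fixes $\{w=0\}$ pointwise.

Put $G=\eta\,s(y,z)\,v$. Along $\{v=0\}$, formula \eqref{eq:field} gives $X_G=-\eta s\,\partial_u$. The trajectory of $X_G$ through $(y,0,z)$ is therefore $(y,-\eta ts(y,z),z)$. The field $T_*X_G$ has Hamiltonian $G\circ T^{-1}$, and its trajectory through $(y,0,z)$ is
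\begin{equation}\label{eq:helix}
t\longmapsto\bigl(y,\,w_t,\,z-t^4s(y,z)^4\bigr),\qquad |w_t|=\eta\,t\,s(y,z).
\end{equation}
As $\eta\to0$, this converges to the path \eqref{eq:path}, uniformly over $\sigma_+$.

\medskip
\noindent\emph{Step 3. The cutoff.}
Choose a function $\beta$, independent of $\eta$, that equals $1$ near $\sigma_+$ and has compact support in the coordinate domain minus $L$. Let $\psi$ be the time-one map of $\beta\cdot(G\circ T^{-1})$. It fixes $L$. It also fixes $\sigma\setminus\sigma_+\subseteq\sigma_-$, because the Hamiltonian vanishes near each point of this set. For small $\eta$, the trajectories \eqref{eq:helix} starting in $\sigma_+$ remain in the interior of $\{\beta=1\}$ and end in $O$. Hence $\psi(L\cup\sigma)\subset O$, and we take $\varphi=\psi^{-1}$.
\end{proof}

\section{Trading}\label{s:trading}

A \emph{box} is a set $\Pi=F\times[a,b]$ in Darboux coordinates, where $F\subset\R^{2n}$ is a closed cube. It is \emph{based on} an open set $O$ if $O\cap\Pi$ is grounded. A smooth isotopy can then stretch $O$ over any compact subset of $\Int\Pi$. A contact isotopy may be unable to do so. The following trade achieves the same coverage with the help of two receivers.

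\begin{proposition}\label{p:trade}
Let $O,V_2,V_3\subseteq M$ be nonempty open sets, and let $\Pi$ be a box based on $O$. If a compact set $A$ satisfies
\[
A\subseteq O\cup V_2\cup V_3\cup\Int\Pi,
\]
then there are $\varphi_1,\varphi_2,\varphi_3\in\Cont(M)$ with $A\subseteq\varphi_1(O)\cup\varphi_2(V_2)\cup\varphi_3(V_3)$.
\end{proposition}

\begin{proof}
\noindent\emph{Step 1. The region to be transferred.}
The set $E=A\setminus(O\cup V_2\cup V_3)$ is compact in $\Int\Pi$. Choose $a'\in(a,b)$ with $F\times[a,a']\subset O$. Choose a continuous function $g\colon F\to[a',b)$ that equals $a'$ outside a compact set $F_0\subset\Int F$ and satisfies $E\subset\{z<g(x)\}$. Put
\[
R=\{(x,z):x\in F,\ a\le z\le g(x)\}.
\]
Then $E\subset\Int R$. The compact set $A\setminus\Int R$ is covered by $O$, $V_2$, and $V_3$, so we can write
\[
A\setminus\Int R=K_1\cup K_2\cup K_3
\]
with compact sets $K_1\subset O$, $K_2\subset V_2$, and $K_3\subset V_3$. From now on the receivers are required to retain only $K_2$ and $K_3$, which miss $\Int R$.

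Let $L$ be the union of $K_1$, the set $F\times[a,a']$, and the vertical segments from the points of $K_1\cap R$ to the bottom of $R$. Since $\Pi$ is based on $O$, the set $L$ is a compact subset of $O$. Moreover, $L\cap R$ is grounded, and
\begin{equation}\label{eq:rest}
R\setminus L\subseteq\{(x,z):x\in F_0,\ a'\le z\le g(x)\}.
\end{equation}

\medskip
\noindent\emph{Step 2. Thickening the filling of the base.}
Choose $\delta>0$ so that $a'-3\delta>a$ and $\max g+3\delta<b$. We also require, for $j=2,3$, that every subset of $\Pi$ of diameter at most $6\delta$ that meets $K_j$ lie in $V_j$.

Take the cells of \S\ref{s:filling}, with $\varepsilon$ so small that each cell $P$ meeting $F_0$ lies in $\Int F$, has diameter less than $\delta$, and satisfies
\[
|g(x)-g(c)|+\tfrac12|\omega(c,x-c)|<\delta\qquad\text{for }x\in P,
\]
where $c$ is the center of $P$. For such a cell put
\[
\zeta=z-g(c)+\tfrac12\omega(c,x-c).
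\]
By \eqref{eq:recenter}, $(x-c,\zeta)$ are Darboux coordinates. Over $P$, the function $\zeta$ differs by less than $\delta$ from each of $z-g(c)$ and $z-g(x)$. Define a column and a head by
\[
Q_P=\{x\in P,\ a'-g(c)-2\delta<\zeta<2\delta\},\qquad
Q_P^+=\{x\in P,\ -\delta<\zeta<2\delta\}.
\]
The estimates give
\begin{equation}\label{eq:column}
\{x\in P,\ a'\le z\le g(x)\}\subset Q_P\subset\Int\Pi .
\end{equation}

A point of $Q_P$ outside $\Int R$ satisfies $z\ge g(x)$, and hence $\zeta>-\delta$. Therefore $K_j\cap Q_P\subseteq Q_P^+$ for $j=2,3$. The head has diameter at most $6\delta$, so it lies in $V_j$ whenever $Q_P$ meets $K_j$. Columns over distinct cells of one family are disjoint. Thus the columns $Q_P$ with $P\in\mathcal P_j$ satisfy the hypotheses of Proposition~\ref{p:columns} for the pair $K_j\subset V_j$.

\medskip
\noindent\emph{Step 3. The share of the donor.}
By Lemma~\ref{l:grid}, the set $R\cap(\Lambda\times\R)$ is a finite union of walls $\sigma_1,\ldots,\sigma_k$. Each is a union of whole vertical segments of $R$. Hence $L\cup\sigma_1\cup\cdots\cup\sigma_{i-1}$ meets $\sigma_i$ in a grounded set. Applying Proposition~\ref{p:wall} to the walls in turn, we obtain $\varphi_1\in\Cont(M)$ with
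\[
L\cup\bigl(R\cap(\Lambda\times\R)\bigr)\subset\varphi_1(O).
\]

\medskip
\noindent\emph{Step 4. The shares of the receivers.}
Let $F_1$ be the set of $x\in F_0$ for which the segment $\{x\}\times[a,g(x)]$ is not contained in $\varphi_1(O)$. This set is compact and misses $\Lambda$. By Lemma~\ref{l:grid}, it is covered by the finitely many cells of $\mathcal P_2$ and $\mathcal P_3$ that meet $F_0$. Choose compact sets $P'\subset P$ in these cells whose union still contains $F_1$, and put
\[
Z_P=\{x\in P',\ a'\le z\le g(x)\}.
\]
By \eqref{eq:column}, $Z_P$ is a compact subset of $Q_P$. For $j=2,3$, Proposition~\ref{p:columns} gives $\varphi_j\in\Cont(M)$ such that $\varphi_j(V_j)$ contains $K_j$ and all the sets $Z_P$ with $P\in\mathcal P_j$.

By \eqref{eq:rest}, a point of $R$ outside $\varphi_1(O)$ lies in some $Z_P$. The three new sets therefore cover $R$. They also cover $K_1\cup K_2\cup K_3$, and hence $A$.
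\end{proof}

\section{Sufficiency of the smooth condition}\label{s:sufficiency}

We say that a triple of open sets \emph{can cover} $A$ if their images under three elements of $\Cont(M)$ cover $A$. This property is preserved when one of the sets is enlarged or is replaced by its image under an element of $\Cont(M)$.

Call a smooth function $\rho$ on $M$ a \emph{collar function} if $\{\rho\le1\}$ is compact, $\{\rho<0\}$ is nonempty, and $\rho$ has no critical points in $\{0\le\rho\le1\}$.

\begin{lemma}\label{l:chain}
For every collar function $\rho$ there are open sets
\[
\{\rho<0\}=O_0\subseteq O_1\subseteq\cdots\subseteq O_m=\{\rho<1\}
\]
such that $O_k\subseteq O_{k-1}\cup\Int\Pi_k$ for some box $\Pi_k$ based on $O_{k-1}$.
\end{lemma}
\begin{proof}
Let $y$ be a point of the compact set $S=\{0\le\rho\le1\}$. By Lemma~\ref{l:chart}, it lies in the interior of a box $\Pi_y$ on which $\partial_z\rho>0$. Narrowing the base, we can arrange that $\rho<\rho(y)-2\eta_y$ on the bottom of $\Pi_y$ for some $\eta_y>0$. Put
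\[
U_y=\Int\Pi_y\cap\{\rho>\rho(y)-\eta_y\}.
\]
Cover $S$ by finitely many such sets $U_{y_1},\ldots,U_{y_r}$. Choose functions $\chi_i\ge0$ with compact support in $U_{y_i}$ whose sum is at most $1$ and equals $1$ on $S$. For an integer $N\ge1$, put
\[
O_{k,i}=\Bigl\{\rho<\frac{k+\chi_1+\cdots+\chi_i}{N}\Bigr\},\qquad 0\le k<N,\quad 0\le i\le r.
\]
Then $O_{k,0}=\{\rho<k/N\}$ and $O_{k,r}=\{\rho<(k+1)/N\}$. In lexicographic order these sets increase from $\{\rho<0\}$ to $\{\rho<1\}$, and $O_{k,i}\setminus O_{k,i-1}\subset U_{y_i}$.

Take $N$ so large that, for every $i$, we have $1/N<\eta_{y_i}$ and
\[
\partial_z\Bigl(\rho-\frac{\chi_1+\cdots+\chi_{i-1}}N\Bigr)>0\quad\text{on }\Pi_{y_i}.
\]
Suppose that $O_{k,i}\ne O_{k,i-1}$. Then $\rho<(k+1)/N$ at some point of $U_{y_i}$. On the bottom of $\Pi_{y_i}$ it follows that $\rho<(k+1)/N-\eta_{y_i}<k/N$, so the bottom lies in $O_{k,i-1}$. The displayed inequality now shows that $\Pi_{y_i}$ is based on $O_{k,i-1}$. Deleting repetitions gives the required sequence.
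\end{proof}

\begin{proposition}[Removing a collar]\label{p:collar}
Let $\rho$ be a collar function, let $V_2,V_3$ be nonempty open sets, and let $A$ be compact. If $(\{\rho<1\},V_2,V_3)$ can cover $A$, then so can $(\{\rho<0\},V_2,V_3)$.
\end{proposition}
\begin{proof}
We descend along the sequence of Lemma~\ref{l:chain}. Suppose that
\[
A\subseteq\varphi_1(O_k)\cup\varphi_2(V_2)\cup\varphi_3(V_3),\qquad\varphi_j\in\Cont(M).
\]
In the Darboux coordinates transported by $\varphi_1$, the set $\varphi_1(\Pi_k)$ is a box based on $\varphi_1(O_{k-1})$. Its interior contains $\varphi_1(O_k\setminus O_{k-1})$. By Proposition~\ref{p:trade}, the triple $(O_{k-1},V_2,V_3)$ can cover $A$.
\end{proof}

\begin{proposition}\label{p:isotopy}
Let $V_1,V_2,V_3$ be nonempty open sets, let $A$ be compact, and let $h\in\Diff(M)$. If $A\subseteq h(V_1)\cup V_2\cup V_3$, then $(V_1,V_2,V_3)$ can cover $A$.
\end{proposition}
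\begin{proof}
The set $K=h^{-1}(A\setminus(V_2\cup V_3))$ is compact in $V_1$, and we may assume that it is nonempty. Choose a collar function $\rho$ with $K\subset\{\rho<0\}$ and $\{\rho\le1\}\subset V_1$. Such a function is obtained by rescaling a bump function near a regular value.

Let $h_t$ be an isotopy from the identity to $h$. By compactness, there are $0=t_0<\cdots<t_m=1$ with
\[
h_{t_{i+1}}\{\rho<0\}\subseteq h_{t_i}\{\rho<1\}\qquad\text{for all }i.
\]
If $(h_{t_{i+1}}\{\rho<0\},V_2,V_3)$ can cover $A$, then so can $(h_{t_i}\{\rho<1\},V_2,V_3)$. Proposition~\ref{p:collar}, applied to $\rho\circ h_{t_i}^{-1}$, shows that $(h_{t_i}\{\rho<0\},V_2,V_3)$ can cover $A$ as well. The triple with $t=1$ covers $A$ by the choice of $\rho$. Descending to $t=0$ proves the proposition, since $\{\rho<0\}\subset V_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Condition (ii) implies (i) because $\Cont(M)\subseteq\Diff(M)$. Suppose that (i) holds and that $h_i\notin\Cont(M)$ for some $i$. Since $\ell\ge3$, we can choose two further labels $j$ and $k$. Let $A'$ be the compact set obtained from $A$ by removing the sets $h_r(V_r)$ with $r\notin\{i,j,k\}$. Proposition~\ref{p:isotopy} gives $\varphi_i,\varphi_j,\varphi_k\in\Cont(M)$ with
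\[
A'\subseteq\varphi_i(V_i)\cup\varphi_jh_j(V_j)\cup\varphi_kh_k(V_k).
\]
Replace $h_i,h_j,h_k$ by $\varphi_i,\ \varphi_jh_j,\ \varphi_kh_k$. Condition (i) still holds. Every map that belonged to $\Cont(M)$ still belongs to it, and the map with label $i$ now does too. After at most $\ell$ steps we reach (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:number}]
Put $\ell=\max\{\B(M),3\}$, and let $U$ be a contact chart. Choose closed smooth balls $D_1,\ldots,D_\ell$ covering $M$. Each can be shrunk and moved into $U$ by an ambient isotopy, so $D_i\subset h_i(U)$ for some $h_i\in\Diff(M)$. By Theorem~\ref{th:main}, $\ell$ images of $U$ under contactomorphisms cover $M$. Thus
\[
\B(M)\le\C(M,\xi)\le\max\{\B(M),3\}.
\]
Proposition~\ref{p:two} determines when $\C(M,\xi)=2$, and in all other cases $\C(M,\xi)\ge3$. This proves the formula. A closed manifold that is a union of two open balls is homeomorphic to a sphere~\cite{Br}, which gives the last assertion.
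\end{proof}

\section{Lusternik--Schnirelmann category estimates}\label{s:ls}

Singhof proved that a closed $k$-connected manifold $M$ of dimension $m\ge4$ with $\cat M\ge3$ satisfies $\B(M)=\cat M$ whenever $\cat M\ge\frac{m+k+4}{2(k+1)}$~\cite{Si}. Theorem~\ref{th:number} carries this over to contact charts.

\begin{corollary}
Let $(M,\xi)$ be a closed $k$-connected contact manifold of dimension $2n+1\ge5$, where $k\ge0$. If
\[
\cat M\ge\max\Bigl\{3,\ \frac{2n+k+5}{2(k+1)}\Bigr\},
\]
then $\C(M,\xi)=\cat M$.
\end{corollary}

Theorem~\ref{th:main} also gives bounds that are independent of the fundamental group, once the covering sets are allowed to carry it.

\begin{corollary}\label{c:graph}
Let $(M,\xi)$ be a closed connected contact manifold of dimension $2n+1\ge5$. Let $V\subseteq M$ be a connected open set such that $\pi_1(V)\to\pi_1(M)$ is onto. Then $n+1$ images of $V$ under elements of $\Cont(M)$ cover $M$.
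\end{corollary}
\begin{proof}
Take a smooth triangulation of $M$. For $1\le j\le n+1$, the barycenters of the simplices of dimensions $2j-2$ and $2j-1$ span a graph in the barycentric subdivision. The derived neighborhoods of these graphs cover $M$; see~\cite[\S5]{Sa}. Hence $M$ is covered by $n+1$ smooth compact handlebodies with handles of index at most $1$.

The spine of each handlebody is homotopic into $V$ by hypothesis, and so it is isotopic into $V$ by general position. The handlebody can be shrunk toward its spine, so it too is ambiently isotopic into $V$. Since $n+1\ge3$, Theorem~\ref{th:main} applies.
\end{proof}

For example, $V$ can be an arbitrarily thin neighborhood of a connected isotropic graph carrying $\pi_1(M)$. The number $n+1$ cannot be lowered in general. Let $V$ be a tubular neighborhood of a projective line in $\R P^{2n+1}$, and let $x$ generate $H^1(\R P^{2n+1};\Z_2)$. Then $x^2$ vanishes on every diffeomorphic image of $V$. A cover by $\ell$ such images forces $x^{2\ell}=0$, and hence $\ell\ge n+1$.

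\begin{thebibliography}{99}

\bibitem{BEM} M. S. Borman, Y. Eliashberg, and E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. \textbf{215} (2015), 281--361.

\bibitem{Br} M. Brown, \emph{The monotone union of open $n$-cells is an open $n$-cell}, Proc. Amer. Math. Soc. \textbf{12} (1961), 812--814.

\bibitem{BO} L. Buhovsky and E. Opshtein, \emph{Some quantitative results in $C^0$ symplectic geometry}, Invent. Math. \textbf{205} (2016), 1--56.

\bibitem{CKS} Yu. Chekanov, O. van Koert, and F. Schlenk, \emph{Minimal atlases of closed contact manifolds}, New perspectives and challenges in symplectic field theory, CRM Proc. Lecture Notes 49, Amer. Math. Soc., 2009; arXiv:0807.3047.

\bibitem{Ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.

\bibitem{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

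\bibitem{Lu} E. Luft, \emph{Covering manifolds with open discs}, Illinois J. Math. \textbf{13} (1969), 321--326.

\bibitem{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{Ni} K. Niederkr\"uger, \emph{The plastikstufe---a generalization of the overtwisted disk to higher dimensions}, Algebr. Geom. Topol. \textbf{6} (2006), 2473--2508.

\bibitem{Os} P. A. Ostrand, \emph{Dimension of metric spaces and Hilbert's problem 13}, Bull. Amer. Math. Soc. \textbf{71} (1965), 619--622.

\bibitem{RS} Yu. B. Rudyak and F. Schlenk, \emph{Minimal atlases of closed symplectic manifolds}, Commun. Contemp. Math. \textbf{9} (2007), 811--855.

\bibitem{Sa} R. Sadykov, \emph{Universal bounds for decompositions of PL manifolds}, arXiv:2611.04095.

\bibitem{Si} W. Singhof, \emph{Minimal coverings of manifolds with balls}, Manuscripta Math. \textbf{29} (1979), 385--415.

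\bibitem{Ta} F. Takens, \emph{The minimal number of critical points of a function on a compact manifold and the Lusternik--Schnirelman category}, Invent. Math. \textbf{6} (1968), 197--244.

\end{thebibliography}

\end{document}
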